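\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\ra}{\rightarrow}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Prym varieties up to isogeny]{A Torelli theorem for the isogeny classes of Prym varieties of \'etale coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An isomorphism $\varphi$ between the fundamental groups of two complex projective curves of genus at least 2 matches their finite \'etale covers. Voloch conjectured that $\varphi$ comes from an isomorphism of the curves as soon as matching Galois covers have equivariantly isogenous Jacobians. We prove this conjecture. It is enough to use covers whose monodromy group has order $2^a3^b$. For curves over $\Qbar$ it is even enough that matching Jacobians have the same toric rank at the places above one prime.
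\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus at least 2 and $\pi_1(C)$ its topological fundamental group. A subgroup $U \subset \pi_1(C)$ of finite index defines an \'etale cover $C_U \ra C$, whose Jacobian $JC_U$ is isogenous to the product of $JC$ and the Prym variety of the cover. Given a second curve $C'$ and an isomorphism
$$
\varphi: \pi_1(C) \ra \pi_1(C'),
$$
we write $C'_U \ra C'$ for the cover defined by $\varphi(U)$. We call $\varphi$ {\it geometric} if, up to an inner automorphism, it is induced by an isomorphism $C \ra C'$.

In \cite[Conjecture 2.1]{vo} Voloch conjectured that $\varphi$ is geometric if for every normal subgroup $U$ of finite index there is an isogeny $JC_U \ra JC'_U$ commuting with the action of $\pi_1(C)/U$. A conjecture of a similar flavour is due to Prasad and Rajan \cite{pr}. Over finite fields, Booher and Voloch \cite{bv} recover a curve from $L$-functions of unramified covers.

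The isogenies in the conjecture need not respect the polarizations, nor be induced by $\varphi$, nor be defined over a common finitely generated field. So neither Torelli's theorem nor the anabelian theorem of Mochizuki \cite{mo1} applies directly. The purpose of this paper is to prove the conjecture, under a weaker hypothesis. Fix two different primes $p$ and $\ell$, and call $U$ a {\it $(p,\ell)$-subgroup} if it contains a normal subgroup of $\pi_1(C)$ of index $p^a\ell^b$ for some $a,b$.\\

\noindent
{\bf Theorem.} {\it If $JC_U$ and $JC'_U$ are isogenous for every $(p,\ell)$-subgroup $U$, then $\varphi$ is geometric. In particular, Voloch's conjecture is true.}\\

For curves over $\Qbar$ we need much less than the isogeny classes. Let $t_v(Z)$ denote the toric rank of the Jacobian of a curve $Z$ at a place $v$ of $\Qbar$. We show in Theorem \ref{toric} that $\varphi$ is geometric as soon as
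$$
t_v(C_U) = t_v(C'_U)
$$
for all $(p,\ell)$-subgroups $U$ and all places $v$ above $p$. There is no assumption on the reduction of $C$ at $p$.

The proof compares two estimates for one number. Choose a diffeomorphism $w: C \ra C'$ inducing $\varphi$, and denote its lifts by the same letter. Put
$$
\Omega(U) := \{ \omega \in H^0(K_{C_U}) \mid \omega - w^*\omega' \mbox{ is exact for some } \omega' \in H^0(K_{C'_U}) \}
$$
and $h(U) := \dim \Omega(U)$. The equality of toric ranks forces $h$ to grow linearly with the degree along a suitable sequence of covers whose systoles tend to infinity. On the other hand, such growth is possible only if $\varphi$ is geometric (Theorem \ref{asym}). This second statement is purely analytic.

Several ingredients come from earlier work. Passing to a cover with singular stable reduction is a device of Mochizuki \cite{mo1}, developed further by Tamagawa \cite{ta}. Recovering nodes from the homology of covers is the theme of \cite{mo2}. The convergence of Bergman kernels used in Section 5 is Kazhdan's theorem (see the appendix of \cite{mc}). The comparison of holomorphic functions of finite energy on two discs underlies the universal period map of Nag and Sullivan \cite{ns}. The two deep results which we quote are Faltings' theorem on Tate modules and Shiffman's characterization of holomorphic chains.

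Section 2 collects the facts on admissible covers. In Section 3 we bound $h$ from below by the toric rank, and in Section 4 we construct covers of large toric rank and large systole. Section 5 contains the analytic theorem. The theorem above is deduced in Section 6.

\section{Admissible covers of $\ell$-power degree}

In Sections 2, 3 and 4 a {\it curve} is smooth, projective, connected, of genus at least 2 and defined over $\Qbar \subset \CC$. A {\it cover} is finite, \'etale and connected, and an {\it $\ell$-cover} is a Galois cover whose degree is a power of $\ell$. A {\it place} is a place of $\Qbar$ above $p$. For a number field $K$ we write $G_K = \Gal(\Qbar/K)$.

Let $Z$ be a curve and $Z_v$ its stable reduction at the place $v$. The number
\begin{equation} \label{rank}
t_v(Z) := \#\{\mbox{nodes of } Z_v\} - \#\{\mbox{components of } Z_v\} + 1
\end{equation}
is the dimension of the toric part of the semiabelian reduction of $JZ$ (see \cite[9.2, Example 8]{blr}). Hence it depends only on the isogeny class of $JZ$. We put
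$$
T := H_1(Z(\CC), \ZZ_\ell) \quad \mbox{and} \quad V := T \otimes \QQ_\ell ,
$$
with intersection form $\langle \;,\; \rangle$. If $Z$ is defined over $K$, then $T$ is the Tate module of $JZ$, and $G_K$ acts on $V$ by symplectic similitudes whose multiplier is the cyclotomic character.

Let $\Sigma$ be a closed oriented surface with disjoint circles $\delta_e$, one for each node $e$ of $Z_v$, which cut $\Sigma$ into pieces $\Sigma_x$, one for each component $x$ of $Z_v$. We require that the dual graph is that of $Z_v$ and that the genus of $\Sigma_x$ is the geometric genus $g_x$ of $x$. Since $\ell \neq p$, the $\ell$-covers of $Z$ degenerate as in a complex family. The precise statement is the following (see \cite{amo}, \cite{sa}).

\medskip
(A) {\it The pro-$\ell$ completions of $\pi_1(Z)$ and $\pi_1(\Sigma)$ can be identified so that the following holds. Every $\ell$-cover $\tilde Z \ra Z$ specializes to an admissible cover $\tilde Z_v \ra Z_v$. The dual graph of $\tilde Z_v$, with the action of the Galois group, is that of the corresponding cover of $\Sigma$, cut along the preimages of the $\delta_e$. The cover extends to an \'etale cover of the stable models if and only if all $\delta_e$ have trivial monodromy.}
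\medskip

In particular $T = H_1(\Sigma, \ZZ_\ell)$. Let $\gamma_e \in T$ be the class of $\delta_e$ and $T_x \subset T$ the image of $H_1(\Sigma_x, \ZZ_\ell)$. In the group of an abelian $\ell$-cover, the images of $\ZZ_\ell \gamma_e$ and $T_x$ are the stabilizers of the nodes over $e$ and of the components over $x$. So these submodules do not depend on the identification. We have $\gamma_e = 0$ if and only if the node $e$ is separating, and the space
$$
W_v := \sum_e \QQ_\ell \gamma_e
$$
has dimension $t_v(Z)$. The Picard--Lefschetz formula (see \cite[Expos\'e IX, \S 12]{sga} and \cite{amo}) gives:

\medskip
(B) {\it If $Z$ is defined over $K$, some element of $G_K$ acts on $V$ as $1 + N$, where
$$
Ny = \sum_e n_e \langle y, \gamma_e \rangle \gamma_e \quad \mbox{with} \quad n_e \in \QQ_\ell, \qquad N^2 = 0, \qquad N(V) = W_v.
$$}

Finally, we need the theorem of Faltings \cite{fa}.

\medskip
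(C) {\it For an abelian variety $A$ over a number field $K$, the $G_K$-module $H_1(A(\CC),\QQ_\ell)$ is semisimple, and its algebra of endomorphisms is $\End_K(A) \otimes \QQ_\ell$.}

\begin{lem} \label{semisimple}
Let $M \subset V$ be a subspace which is stable under an open subgroup $G$ of $G_K$. Then $N(M) \subset M$. If $N(M) = 0$, then $M \cap W_v = 0$.
\end{lem}

\begin{proof}
Some element of $G$ acts as $1 + mN$ with $m \geq 1$, which gives the first assertion. By (C) there is a $G$-stable complement $M'$ of $M$. If $N(M) = 0$, then $W_v = N(M') \subset M'$.
\end{proof}

We call a cover $\tilde Z \ra Z$ {\it $v$-\'etale} if it extends to a finite \'etale cover of the stable model of $Z$ at $v$. That cover is then the stable model of $\tilde Z$. Compositions and Galois closures of $v$-\'etale covers are $v$-\'etale.

\begin{lem} \label{etale}
Let $\tilde Z \ra Z$ be a $v$-\'etale $\ell$-cover of degree $d$. Then
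$$
t_v(\tilde Z) - 1 \geq d\,(t_v(Z) - 1),
$$
and every node of $\tilde Z_v$ over a non-separating node of $Z_v$ is non-separating.
\end{lem}

\begin{proof}
Every node has $d$ preimages and every component has at most $d$, so the inequality follows from \eqref{rank}. In the cover of $\Sigma$, the class of a circle over $\delta_e$ maps to $\gamma_e$. So it is non-zero if $\gamma_e$ is.
\end{proof}

\begin{lem} \label{separating}
Let $\delta$ be a separating simple closed curve on a closed oriented surface. Consider a connected finite abelian covering in whose group the homology of each of the two sides of $\delta$ has non-zero image. Then all circles over $\delta$ are non-separating.
\end{lem}

\begin{proof}
The monodromy along $\delta$ is trivial. Cut the covering surface along the circles over $\delta$. Each piece has degree at least 2 over one side of $\delta$, and so has at least 2 boundary circles. Hence the dual graph contains a cycle. The group is transitive on the edges, so every edge lies on a cycle.
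\end{proof}

\section{The condition $(*)$}

Let $Z$ and $Z'$ be curves and $\varphi: \pi_1(Z) \ra \pi_1(Z')$ an isomorphism. We write $h(Z,Z')$ for the number $h(\pi_1(Z))$ of the introduction. The subject of this section is the condition
\begin{equation*}
(*) \left\{ \begin{array}{l}
t_v(Z_U) = t_v(Z'_U) \mbox{ for every place } v \\
\mbox{and every cyclic $\ell$-cover } Z_U \ra Z.
\end{array} \right.
\end{equation*}
First we read off vanishing cycles from these numbers. We count nodes and components of admissible covers by means of their stabilizers, as is done in \cite{be} for double covers and in \cite[Section 3]{lo} for $S_3$-covers.

\begin{lem} \label{lines}
The numbers $t_v(Z_U)$, for the cyclic $\ell$-covers $Z_U \ra Z$, determine a finite set $\cL_v(Z)$ of lines in $V$ with the following properties.

{\em (a)} If $Z$ is defined over $K$ and $\sigma \in G_K$, then $\cL_{\sigma v}(Z) = \sigma \cL_v(Z)$.

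{\em (b)} If $Z_v$ has no separating node, then $\cL_v(Z)$ is the set of all lines $\QQ_\ell \gamma_e$.
\end{lem}

\begin{proof}
Let $H \subset V$ be a hyperplane. It is the kernel of a linear form $\chi$ with $\chi(T) = \ZZ_\ell$. Let $Z_n \ra Z$ be the cover given by $\chi$ modulo $\ell^n$. By (A), the number of nodes over $e$ is $\ell^n$ if $\gamma_e \in H$, and is bounded independently of $n$ otherwise. The same holds for the components over $x$, with $T_x$ in place of $\gamma_e$. Therefore
$$
\lim_{n \ra \infty} \frac{t_v(Z_n)}{\ell^n} = \#\{e \mid \gamma_e \in H\} - \#\{x \mid T_x \subset H\}.
$$
Let $\Lambda \subset V$ be a subspace of dimension at most 1. On a dense Zariski open set of hyperplanes containing $\Lambda$, this limit has the value
$$
\tau(\Lambda) := \#\{e \mid \gamma_e \in \Lambda\} - \#\{x \mid T_x \subset \Lambda\}.
$$
Define $\cL_v(Z)$ as the set of lines $\Lambda$ with $\tau(\Lambda) > \tau(0)$. Each of them is spanned by some $\gamma_e$, so the set is finite. Assertion (a) holds by transport of structure.

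For (b) it suffices to see that every $T_x$ has rank at least 2. This is clear if $g_x \geq 1$. Otherwise $\Sigma_x$ is a sphere with $k \geq 3$ holes. The rank of $T_x$ is then $k - m$, where $m$ is the number of connected components of the complement of the open piece $\Sigma_x$. Since no $\delta_e$ separates, each of these components is adjacent to at least 2 holes. Hence $k - m \geq k/2 > 1$.
\end{proof}

\begin{prop} \label{lower}
Suppose that $(*)$ holds and that $v$ is a place such that $Z_v$ has no separating node. Then
$$
h(Z,Z') \geq \tfrac12\, t_v(Z).
$$
\end{prop}

\begin{proof}
Let both curves be defined over $K$, and identify their $\ell$-adic homology groups by means of $\varphi$. We obtain two representations $a$ and $a'$ of $G_K$ on $V$. The two intersection forms agree up to sign, so
$$
\theta(\sigma) := a'(\sigma)^{-1} a(\sigma)
$$
is symplectic for every $\sigma \in G_K$.

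By $(*)$ we have $\cL_{\sigma v}(Z) = \cL_{\sigma v}(Z')$ for all $\sigma$. By Lemma \ref{lines} (a), the map $\theta(\sigma)$ therefore permutes the finite set $\cL := \cL_v(Z)$. By continuity there is an open subgroup $G \subset G_K$ such that
$$
a(\sigma)\Lambda = a'(\sigma)\Lambda \quad \mbox{for all } \sigma \in G \mbox{ and } \Lambda \in \cL.
$$
We may assume that the Zariski closure of $a(G)$ is connected.

Let $\Lambda \in \cL$ and let $M_\Lambda$ be the span of $a(G)\Lambda$. For $\sigma, \rho \in G$ we have
$$
a(\sigma) a(\rho) \Lambda = a'(\sigma\rho)\Lambda = a'(\sigma) a(\rho) \Lambda.
$$
So $a(G)\Lambda$ lies in the union of the eigenspaces of $\theta(\sigma)$. Its Zariski closure is irreducible, hence it lies in a single eigenspace. Thus $\theta(\sigma)$ acts on $M_\Lambda$ by a scalar $c_\Lambda(\sigma)$.

We claim that $c_\Lambda^2 = 1$. For a function $c: G \ra \QQ_\ell^*$, let $M^c$ be the sum of those $M_\Lambda$ with $c_\Lambda = c$. Then $M^c \cap M^{c'} = 0$ for $c \neq c'$. Since $\theta(\sigma)$ is symplectic, $\langle M^c, M^{c'} \rangle = 0$ unless $cc' = 1$. By Lemma \ref{lines} (b), each $\gamma_e$ lies in one of these spaces. The formula in (B) and Lemma \ref{semisimple} now give
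$$
N(M^c) \subset M^{1/c} \cap M^c.
$$
If $c = c_\Lambda$ and $c^2 \neq 1$, it follows that $N(M^c) = 0$. This contradicts Lemma \ref{semisimple}, because $\Lambda \subset M^c \cap W_v$. The claim is proved.

The functions $c_\Lambda$ are continuous, so after shrinking $G$ they are all equal to 1. Then $a$ and $a'$ agree on the $G$-stable space $M := \sum_\Lambda M_\Lambda$, which contains $W_v$.

It remains to pass to Hodge structures. Put $A := JZ \times JZ'$. Shrinking $G$ again, we may assume that it fixes all endomorphisms of $A$. Let $\cE$ be the commutant of $\End(A)$ in $\End_\QQ H_1(A,\QQ)$. By (C) and the double centralizer theorem, the $\QQ_\ell$-algebra generated by the action of $G$ on $H_1(A,\QQ_\ell)$ is $\cE \otimes \QQ_\ell$. Let $\Phi \subset H_1(A,\QQ)$ be the graph of $\varphi_*$ and
$$
B := \{ y \in H_1(A,\QQ) \mid \cE y \subset \Phi \}.
$$
This definition is linear, so it commutes with extension of scalars. The graph of $\varphi_*|_M$ is $G$-stable, hence contained in $B \otimes \QQ_\ell$. Therefore $\dim B \geq t_v(Z)$.

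The complex structure of $H_1(A,\RR)$ commutes with $\End(A)$, so it belongs to $\cE \otimes \RR$. As $B$ is $\cE$-stable, it is a Hodge substructure. It is contained in $\Phi$. So it projects isomorphically onto a Hodge substructure of $H_1(Z,\QQ)$ on which $\varphi_*$ is a morphism of Hodge structures. Under Poincar\'e duality $\varphi_*$ becomes $\pm (w^*)^{-1}$. This gives $h(Z,Z') \geq \frac12 \dim B$.
\end{proof}

\section{Covers of large toric rank}

The first step of the next proof is well known (compare \cite{mo1} and \cite{ta}).

\begin{prop} \label{start}
For every curve $C$ and every place $v$ there is a cover $Y \ra C$, given by a $(p,\ell)$-subgroup, such that $t_v(Y) \geq 2$ and $Y_v$ has no separating node.
\end{prop}

\begin{proof}
Let $g$ be the genus of $C$, and let $Z \ra C$ be the cover with group $\Delta = H_1(C,\ZZ/p\ZZ) \simeq (\ZZ/p\ZZ)^{2g}$. Suppose that $Z_v$ is smooth. The group $\Delta$ acts on the smooth model, and by \cite[Theorem 1.11]{dm} it acts faithfully on $Z_v$. The intersection number of the diagonal with the graph of a non-trivial element of $\Delta$ is 0 on the generic fibre, hence also on the special fibre. So $\Delta$ acts freely on $Z_v$. Then $Z_v/\Delta$ has genus $g$ and $p$-rank at least $2g$, which is impossible. Hence $Z_v$ is singular.

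Let $Y \ra Z$ be the cover with group
$$
\Delta_1 := T \big/ \big(\ell T + \textstyle\sum_e \ZZ_\ell \gamma_e \big).
$$
It is $v$-\'etale. The group $\Delta_1$ is the first homology, with coefficients in $\ZZ/\ell\ZZ$, of the space obtained from $\Sigma$ by contracting each $\delta_e$ to a point. In particular, the image of $T_x$ in $\Delta_1$ has order $\ell^{2g_x}$. If $k_x$ denotes the number of branches of nodes on $x$, then \eqref{rank} gives
$$
t_v(Y) - 1 = |\Delta_1| \sum_x \Big( \frac{k_x}{2} - \ell^{-2g_x} \Big).
$$
Every summand is positive, since $k_x \geq 1$, and $k_x \geq 3$ if $g_x = 0$. So $t_v(Y) \geq 2$.

Both sides of a separating circle $\delta_e$ have positive genus, so their homology has non-zero image in $\Delta_1$. By Lemmas \ref{etale} and \ref{separating}, no node of $Y_v$ is separating.
\end{proof}

A fixed loop on $Z$ may lift to closed loops in all $v$-\'etale covers. We get around this by moving the place.

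\begin{lem} \label{move}
Let $Z$ be a curve defined over a number field $L$, let $v$ be a place, and let $y_1, \dots, y_k \in H_1(Z,\ZZ)$ be non-zero. Then there are $\sigma \in G_L$ and a cyclic $\ell$-cover of $Z$ which is $\sigma v$-\'etale and has non-trivial monodromy along every $y_j$.
\end{lem}

\begin{proof}
Enlarging $L$, we may assume that the image of $G_L$ in $\mathrm{GL}(V)$ has connected Zariski closure. Suppose that for every $\sigma \in G_L$ some $y_j$ lies in $\sigma W_v = W_{\sigma v}$. By irreducibility, one and the same $y_j$ does so for all $\sigma$. The submodule $M$ generated by this $y_j$ is then contained in $W_v$, and so $N(M) = 0$. This contradicts Lemma \ref{semisimple}.

Hence there are $\sigma \in G_L$ and a linear form $\chi$ on $V$ which vanishes on $W_{\sigma v}$ and on none of the $y_j$. We normalize it so that $\chi(T) = \ZZ_\ell$. By (A), the cover given by $\chi$ modulo $\ell^n$ has the required properties for large $n$.
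\end{proof}

The {\it systole} of a curve is the length of its shortest closed geodesic for the metric of curvature $-1$. The geodesics of this length are simple and finite in number.

\begin{prop} \label{tower}
Let $Y$ be a curve defined over $K$ and $v$ a place. There are $\ell$-covers $Y_i \ra Y$ and elements $\sigma_i \in G_K$, for $i \geq 1$, such that $Y_i \ra Y$ is $\sigma_i v$-\'etale and the systole of $Y_i$ tends to infinity.
\end{prop}

\begin{proof}
Call a cover $Z \ra Y$ {\it good} if it is a composition of cyclic $\ell$-covers and is $v'$-\'etale for some $v' \in G_K v$. If such a cover is defined over $L \supset K$, then it is $\sigma v'$-\'etale for every $\sigma \in G_L$. So, if we apply Lemma \ref{move} to $Z$, $L$ and $v'$, the resulting cover of $Z$ is again good over $Y$.

Let $Z \ra Y$ be good and let $s$ be the systole of $Z$. Apply Lemma \ref{move} to the classes of the non-separating geodesics of length $s$, together with one non-zero class from each side of each separating geodesic of length $s$. In the resulting cover, every closed geodesic of length $s$ lies over a separating one. By Lemma \ref{separating} it is non-separating. A second application of Lemma \ref{move}, to the classes of these geodesics, gives a good cover whose systole is larger than $s$.

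The systole of a cover of $Y$ is the length of a closed geodesic of $Y$, and there are only finitely many such lengths below a given bound. Hence there are good covers of arbitrarily large systole. Their Galois closures over $Y$ are the required covers.
\end{proof}

\section{Common holomorphic forms}

In this section $Y = \DD/\Gamma$ and $Y' = \DD/\Gamma'$ are arbitrary compact Riemann surfaces of genus at least 2, where $\DD$ is the unit disc with its metric of curvature $-1$. Let $\varphi: \Gamma \ra \Gamma'$ be an isomorphism. By the Dehn--Nielsen theorem there is a diffeomorphism $w: \DD \ra \DD$ with $w \circ \gamma = \varphi(\gamma) \circ w$ for all $\gamma \in \Gamma$. It is bi-Lipschitz, and it may reverse the orientation.

\begin{thm} \label{asym}
Let $\Gamma_i \subset \Gamma$ be normal subgroups of finite index $d_i$ such that the systole of $Y_i = \DD/\Gamma_i$ tends to infinity. Suppose that there is a constant $c > 0$ with $h(\Gamma_i) \geq c\, d_i$ for all $i$. Then there is a biholomorphic map $\psi: \DD \ra \DD$ with $\psi \circ \gamma = \varphi(\gamma) \circ \psi$ for all $\gamma \in \Gamma$.
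\end{thm}

We assume the hypotheses of the theorem for the rest of the section. The symbol $\| \cdot \|$ denotes $L^2$-norms, and $H^1_0$ is the completion of $C_c^\infty(\DD)$ for the norm $\|u\| + \|du\|$. Let $\cP$ be the vector space of pairs $(G,G')$ of holomorphic functions on $\DD$ such that
$$
\|dG\| < \infty, \qquad \|dG'\| < \infty, \qquad G - G' \circ w \in H^1_0.
$$
If $(G,G') \in \cP$ and $\gamma \in \Gamma$, then $(G \circ \gamma, G' \circ \varphi(\gamma)) \in \cP$.

\begin{lem} \label{pair}
There is a pair $(F,F') \in \cP$ with $F$ non-constant.
\end{lem}

\begin{proof}
We identify forms on $Y_i$ and on $Y_i' = \DD/\varphi(\Gamma_i)$ with their lifts to $\DD$. Every compact subset of $\DD$ injects into $Y_i$ and into $Y'_i$ for large $i$. So a sequence of holomorphic 1-forms of bounded norm on these surfaces has a subsequence which converges locally uniformly to a square integrable form on $\DD$.

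The sum of the pointwise squared norms of an orthonormal basis of $\Omega(\Gamma_i)$ is a $\Gamma$-invariant function with mean value at least $c/\area(Y)$. Hence there are points $x_i$ in a fixed compact subset of $\DD$ and forms $\omega_i \in \Omega(\Gamma_i)$ with
$$
\|\omega_i\| = 1 \quad \mbox{and} \quad |\omega_i(x_i)|^2 \geq c/\area(Y).
$$
Let $\omega'_i$ be the holomorphic form on $Y'_i$ such that $\eta_i := \omega_i - w^*\omega'_i$ is exact. The form $\omega_i'$ has minimal norm in its cohomology class and $w$ is bi-Lipschitz, so $\|\omega'_i\|$ and $\|\eta_i\|$ are bounded. Passing to a subsequence, we get limits $\omega_i \ra dF \neq 0$ and $\omega'_i \ra dF'$, both square integrable. Put $\eta := dF - w^*dF'$.

We claim that $\eta$ is orthogonal to all square integrable harmonic forms on $\DD$. Let $\beta_i(x)$ be the maximum of $|\kappa(x)|^2$ over the holomorphic 1-forms $\kappa$ of norm 1 on $Y_i$. The same maximum for $\DD$ equals $1/4\pi$ at every point. If all balls isometric to $\{|z| < r\} \subset \DD$ inject into $Y_i$, restriction to such a ball gives $\beta_i \leq 1/(4\pi r^2)$. On the other hand, if $g_i$ is the genus of $Y_i$, the mean value of $\beta_i$ is
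$$
\frac{g_i}{4\pi(g_i - 1)} > \frac{1}{4\pi}.
$$
The functions $\beta_i$ are $\Gamma$-invariant, so they converge to $1/4\pi$ in $L^1(Y)$. After passing to a subsequence, $\beta_i(x) \ra 1/4\pi$ for almost all $x \in \DD$.

Fix such a point $x$, and let $\kappa_i$ be a form of norm 1 on $Y_i$ which realizes $\beta_i(x)$. A subsequence converges to a form $\kappa$ on $\DD$ with $\|\kappa\| \leq 1$ and $|\kappa(x)|^2 = 1/4\pi$. Therefore $\|\kappa\| = 1$, and $\kappa$ is a multiple of the reproducing kernel of $\DD$ at $x$. Given $\epsilon > 0$, choose a compact set $X \subset \DD$ with $\int_X |\kappa|^2 > 1 - \epsilon^2$. For large $i$ in the subsequence, $\kappa_i$ has norm less than $\epsilon$ outside the image of $X$. Since $\eta_i$ is exact on $Y_i$,
$$
0 = (\eta_i, \kappa_i)_{Y_i} = (\eta_i, \kappa_i)_X + O(\epsilon).
$$
In the limit we obtain $(\eta, \kappa) = 0$, and in the same way $(\eta, \bar\kappa) = 0$. The reproducing kernels at almost all points span a dense subspace of the square integrable holomorphic forms. This proves the claim.

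The form $\eta$ is also closed. By the orthogonal decomposition of square integrable 1-forms \cite[II.3]{fk}, it is an $L^2$-limit of forms $du_n$ with $u_n \in C_c^\infty(\DD)$. On the hyperbolic plane we have $\|u\| \leq 2\|du\|$ for $u \in C_c^\infty(\DD)$. So $u_n$ converges in $H^1_0$ to a function $u$ with $du = \eta$. After adding a constant to $F'$, we have $u = F - F' \circ w$.
\end{proof}

Fix such a pair $(F,F')$. The next lemma rests on the following theorem of Shiffman \cite{sh}; see also \cite{al}.

\medskip
(D) {\it A closed locally rectifiable current of bidegree $(1,1)$ on $\CC^2$ is a locally finite sum $\sum m_j [A_j]$, where the $m_j$ are integers and the $A_j$ are distinct irreducible closed analytic curves.}

\begin{lem} \label{image}
Let $(G,G') \in \cP$. For almost all $z \in \DD$ there is a point $z' \in \DD$ with $F(z) = F'(z')$ and $G(z) = G'(z')$.
\end{lem}

\begin{proof}
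The holomorphic maps $f = (F,G)$ and $f' = (F',G')$ from $\DD$ to $\CC^2$ have finite area. So the currents $\Theta = f_*[\DD]$ and $\Theta' = f'_*[\DD]$ are limits in mass of the images of smaller discs. Hence they are locally rectifiable, positive, of bidegree $(1,1)$ and of finite mass.

Let $\varepsilon = \pm 1$ be the degree of $w$. We claim that $\Theta - \varepsilon\Theta'$ is closed. By the definition of $\cP$ there are smooth maps $f_n: \DD \ra \CC^2$, each equal to $f$ outside a compact set, such that $f_n \ra f' \circ w$ almost everywhere and $df_n \ra d(f' \circ w)$ in $L^2$. Let $\alpha$ be a smooth 1-form with compact support on $\CC^2$. By Stokes' theorem
$$
\int_\DD f^* d\alpha = \int_\DD f_n^* d\alpha.
$$
The $2 \times 2$ minors of $df_n$ converge in $L^1$, and the coefficients of $d\alpha$ are bounded and continuous. So the right hand side tends to $\int_\DD (f' \circ w)^* d\alpha = \varepsilon \Theta'(d\alpha)$, which proves the claim.

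By (D) we have $\Theta - \varepsilon \Theta' = \sum m_j [A_j]$. The mass $\sum |m_j| \area(A_j)$ is finite, whereas every closed analytic curve in $\CC^2$ has infinite area by Lelong's inequality. Hence $\Theta = \varepsilon \Theta'$. Both currents are positive and $\Theta \neq 0$, so $\varepsilon = 1$.

Taking the wedge product with the K\"ahler form of $\CC^2$, we see that $f$ and $f'$ push their area measures forward to the same measure. This measure is concentrated on $f'(\DD)$. So $f(z) \in f'(\DD)$ for almost all $z$.
\end{proof}

In particular $F'$ is non-constant. Consider the closed analytic set
$$
\{ (z,z') \in \DD \times \DD \mid F(\gamma z) = F'(\varphi(\gamma) z') \mbox{ for all } \gamma \in \Gamma \}.
$$
Its dimension is at most 1. Let $R$ be the union of its components of dimension 1. The set $R$ is invariant under the action $(z,z') \mapsto (\gamma z, \varphi(\gamma) z')$ of $\Gamma$. Since $F$ and $F'$ are non-constant, both projections are non-constant on every component of $R$.

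\begin{lem} \label{proper}
The first projection $R \ra \DD$ is proper and surjective.
\end{lem}

\begin{proof}
Since $\|dF'\| < \infty$, almost all fibres of $F'$ are finite. As $F$ is non-constant, the set $F'^{-1}(F(z))$ is finite for almost all $z$. Let $\cP_0 \subset \cP$ be the $\QQ$-span of the $\Gamma$-translates of $(F,F')$. It is countable. By Lemma \ref{image}, for almost all $z$ it is the union of the finitely many subspaces
$$
\{(G,G') \in \cP_0 \mid G(z) = G'(z')\}, \qquad z' \in F'^{-1}(F(z)).
$$
So it equals one of them. Thus the analytic set above is uncountable, and $R \neq \emptyset$.

Consider the conformal pseudometrics
$$
m^2 = \sum_{\gamma \in \Gamma} |d(F \circ \gamma)|^2 \quad \mbox{and} \quad m'^2 = \sum_{\gamma \in \Gamma} |d(F' \circ \varphi(\gamma))|^2
$$
on $\DD$. The series converge locally uniformly, by the mean value inequality and the finiteness of $\|dF\|$ and $\|dF'\|$. The pull-backs of $m$ and $m'$ to $R$, by the first and second projection respectively, coincide. Moreover $m'$ descends to the compact surface $Y'$, where it is continuous and has only finitely many zeros. Hence a half-open path of finite $m'$-length has a limit in $\DD$, and the hyperbolic distance between the ends of a path is bounded in terms of its $m'$-length.

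Let $(z,z') \in R$, and consider a straight segment in $\DD$ starting at $z$. Every local branch of $R$ is a finite branched cover of a disc, so the segment can be lifted locally to $R$. Along any partial lift, the $m'$-length of the second coordinate is at most the $m$-length of the segment. So the lift has a limit in $R$ and can be continued. Therefore the whole segment lifts, which proves surjectivity.

Now choose $z_0$ such that $F'^{-1}(F(z_0))$ is finite, and lift the segment from $z$ to $z_0$. If $z$ stays in a compact set, then $z'$ is joined to the finite set $F'^{-1}(F(z_0))$ by a path of bounded $m'$-length. So $z'$ stays in a compact set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
Put
$$
S := \{ (z,z_1,z_2) \in \DD^3 \mid (z,z_1) \in R \mbox{ and } (z,z_2) \in R \}.
$$
This analytic set has no isolated points, because $R \ra \DD$ is open. By Lemma \ref{proper}, $S/\Gamma$ is compact. The function
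$$
\mu(z_1,z_2) := \log \frac{|1 - z_1 \bar z_2|^2}{(1 - |z_1|^2)(1 - |z_2|^2)}
$$
is invariant under the automorphisms of $\DD$. The numerator exceeds the denominator by $|z_1 - z_2|^2$, so $\mu$ vanishes on the diagonal and is positive elsewhere. Its Levi matrix has the diagonal entries $(1 - |z_j|^2)^{-2}$, and its off-diagonal entries have modulus $|1 - z_1\bar z_2|^{-2}$. Hence $\mu$ is strictly plurisubharmonic off the diagonal.

The function $\mu$ attains a maximum on $S$. Suppose that it is positive, and take a non-constant holomorphic disc in $S$ centred at a point where it is attained. Along this disc $z_1$ is non-constant, since both projections of $R$ have discrete fibres. So near the centre $\mu$ is subharmonic and non-constant, which contradicts the maximum principle.

Hence $z_1 = z_2$ on $S$. This means that $R$ is the graph of a map $\psi: \DD \ra \DD$. By properness $\psi$ is continuous. It is holomorphic outside a discrete set, and therefore everywhere. It is non-constant and satisfies $\psi \circ \gamma = \varphi(\gamma) \circ \psi$. The induced map $Y \ra Y'$ is an isomorphism by the Hurwitz formula, since both surfaces have the same genus, which is at least 2.
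\end{proof}

\section{The isomorphism $\varphi$ is geometric}

We begin with curves over $\Qbar$.

\begin{thm} \label{toric}
Let $C$ and $C'$ be smooth projective curves of genus at least $2$ over $\Qbar \subset \CC$, and let $\varphi: \pi_1(C) \ra \pi_1(C')$ be an isomorphism. Suppose that $t_v(C_U) = t_v(C'_U)$ for every $(p,\ell)$-subgroup $U$ and every place $v$ of $\Qbar$ above $p$. Then $\varphi$ is geometric.
\end{thm}

\begin{proof}
Fix a place $v$ above $p$, and let $Y \ra C$ be the cover of Proposition \ref{start}. Let $Y_i \ra Y$ and $\sigma_i$ be as in Proposition \ref{tower}, let $d_i$ be the degree of $Y_i \ra Y$, and put $v_i := \sigma_i v$. We denote by $Y'$ and $Y'_i$ the corresponding covers of $C'$.

The stable curves $Y_{v_i}$ and $Y_v$ have the same dual graph. By Lemma \ref{etale}, the reduction of $Y_i$ at $v_i$ has no separating node, and
$$
t_{v_i}(Y_i) > d_i\,(t_v(Y) - 1) \geq d_i.
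$$
A cyclic $\ell$-cover of $Y_i$ is obtained from $C$ by a succession of Galois covers whose degrees are powers of $p$ or $\ell$. So it is given by a $(p,\ell)$-subgroup, and the pair $Y_i, Y'_i$ satisfies $(*)$. Proposition \ref{lower} gives $h(Y_i,Y'_i) \geq d_i/2$.

By Theorem \ref{asym} there is a biholomorphic map $\psi$ between the universal covers of $C$ and $C'$ which is $\varphi$-equivariant for a normal subgroup $\Gamma_0 \subset \pi_1(C)$ of finite index. For $\gamma \in \pi_1(C)$, the automorphism $\psi^{-1} \circ \varphi(\gamma) \circ \psi \circ \gamma^{-1}$ of $\DD$ commutes with $\Gamma_0$. A cocompact Fuchsian group has trivial centralizer. So $\psi$ is equivariant for all of $\pi_1(C)$, and it descends to an isomorphism $C \ra C'$ inducing $\varphi$.
\end{proof}

The general case follows by specialization.

\begin{thm} \label{main}
Let $C$ and $C'$ be smooth projective complex curves of genus at least $2$, and let $\varphi: \pi_1(C) \ra \pi_1(C')$ be an isomorphism. If $JC_U$ and $JC'_U$ are isogenous for every $(p,\ell)$-subgroup $U$, then $\varphi$ is geometric.
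\end{thm}

\begin{proof}
We spread out both curves, together with their base points, to smooth projective families with sections over a smooth irreducible variety $S$ over $\Qbar$. The given curves are the fibres over a point $s_0 \in S(\CC)$ which lies on no proper subvariety defined over $\Qbar$. Let $O \subset S(\CC)$ be a contractible open neighbourhood of $s_0$. Parallel transport over $O$ carries $\varphi$ to isomorphisms $\varphi_s: \pi_1(C_s) \ra \pi_1(C'_s)$.

We claim that every $\varphi_s$ satisfies the hypothesis. Let $U$ be a $(p,\ell)$-subgroup. By means of the sections, $\pi_1(S)$ acts on $\pi_1(C)$ and $\pi_1(C')$, and a subgroup of finite index preserves $U$ and $\varphi(U)$. Over the corresponding finite \'etale cover $S_1 \ra S$, the covers $C_U$ and $C'_U$ extend to families. All of this is defined over $\Qbar$, since finite \'etale covers do not change under extension of an algebraically closed field of characteristic 0.

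The two relative Jacobians over $S_1$ have isogenous geometric generic fibres. An isogeny between them is defined over a finite extension of the function field. By \cite[Chapter I, Proposition 2.7]{fc} it extends to an isogeny of abelian schemes over the normalization of $S_1$ in this extension. So all fibres are isogenous. As $O$ lifts to $S_1$, the claim follows.

Toric ranks are isogeny invariants, so by Theorem \ref{toric} the isomorphism $\varphi_s$ is geometric for all $s \in O \cap S(\Qbar)$. In particular $\varphi$ preserves the orientation. The two families, marked compatibly with $\varphi$, define two continuous maps from $O$ to Teichm\"uller space. They agree on the dense subset $O \cap S(\Qbar)$, hence also at $s_0$.
\end{proof}

\begin{cor}[Voloch's conjecture]
Suppose that for every normal subgroup $U_0 \subset \pi_1(C)$ of finite index there is an isogeny $JC_{U_0} \ra JC'_{U_0}$ commuting with the action of $\pi_1(C)/U_0$. Then $\varphi$ is geometric. It suffices to assume this for the normal subgroups of index $2^a3^b$.
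\end{cor}

\begin{proof}
Let $U$ be a $(2,3)$-subgroup, and let $U_0 \subset U$ be a normal subgroup of $\pi_1(C)$ of index $2^a3^b$. The Jacobian $JC_U$ is isogenous to the image of the endomorphism $\sum_{u \in U/U_0} u$ of $JC_{U_0}$, and the same holds for $C'$. An equivariant isogeny maps the first image onto the second. So Theorem \ref{main} applies with $p = 2$ and $\ell = 3$.
\end{proof}

\begin{rem}
The proof uses that $\varphi$ is an isomorphism of the topological fundamental groups, both at the end of Proposition \ref{lower} and throughout Section 5. We make no claim about isomorphisms of their profinite completions.
\end{rem}

\begin{thebibliography}{99}

\bibitem{al} H. Alexander: {\it Holomorphic chains and the support hypothesis conjecture}. J. Amer. Math. Soc. 10 (1997), 123--138.

\bibitem{amo} M. Asada, M. Matsumoto, T. Oda: {\it Local monodromy on the fundamental groups of algebraic curves along a degenerate stable curve}. J. Pure Appl. Algebra 103 (1995), 235--283.

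\bibitem{be} A. Beauville: {\it Prym varieties and the Schottky problem}. Invent. Math. 41 (1977), 149--196.

\bibitem{bv} J. Booher, J. F. Voloch: {\it Recovering algebraic curves from $L$-functions of Hilbert class fields}. Res. Number Theory 6 (2020).

\bibitem{blr} S. Bosch, W. L\"utkebohmert, M. Raynaud: {\it N\'eron Models}. Springer (1990).

\bibitem{dm} P. Deligne, D. Mumford: {\it The irreducibility of the space of curves of given genus}. Publ. Math. IHES 36 (1969), 75--109.

\bibitem{fa} G. Faltings: {\it Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}. Invent. Math. 73 (1983), 349--366.

\bibitem{fc} G. Faltings, C.-L. Chai: {\it Degeneration of Abelian Varieties}. Springer (1990).

\bibitem{fk} H. Farkas, I. Kra: {\it Riemann Surfaces}. Second edition, Springer (1992).

\bibitem{sga} A. Grothendieck: {\it Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7 I). Lecture Notes in Math. 288, Springer (1972).

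\bibitem{lo} H. Lange, A. Ortega: {\it Compactification of the Prym map for non cyclic triple coverings}. arXiv preprint (2011).

\bibitem{mc} C. McMullen: {\it Entropy on Riemann surfaces and the Jacobians of finite covers}. Comment. Math. Helv. 88 (2013), 953--964.

\bibitem{mo1} S. Mochizuki: {\it The profinite Grothendieck conjecture for closed hyperbolic curves over number fields}. J. Math. Sci. Univ. Tokyo 3 (1996), 571--627.

\bibitem{mo2} S. Mochizuki: {\it A combinatorial version of the Grothendieck conjecture}. Tohoku Math. J. 59 (2007), 455--479.

\bibitem{ns} S. Nag, D. Sullivan: {\it Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle}. Osaka J. Math. 32 (1995), 1--34.

\bibitem{pr} D. Prasad, C. S. Rajan: {\it On an Archimedean analogue of Tate's conjecture}. J. Number Theory 99 (2003), 180--184.

\bibitem{sa} M. Sa\"{\i}di: {\it Rev\^etements mod\'er\'es et groupe fondamental de graphe de groupes}. Compositio Math. 107 (1997), 319--338.

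\bibitem{sh} B. Shiffman: {\it Complete characterization of holomorphic chains of codimension one}. Math. Ann. 274 (1986), 233--256.

\bibitem{ta} A. Tamagawa: {\it Resolution of nonsingularities of families of curves}. Publ. Res. Inst. Math. Sci. 40 (2004), 1291--1336.

\bibitem{vo} J. F. Voloch: {\it Recovering curves from isogeny classes of Prym varieties}. arXiv:2609.32065 (2026).

\end{thebibliography}

\end{document}
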